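\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Rigidity and Compactness of Minimal and Harmonic Tori in $\Sph^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that a minimal torus in $\Sph^3$ has only isospectral deformations, as does a harmonic map of positive spectral genus from a fixed conformal torus. Below any bound on the area or energy there are finitely many spectral curves of either kind. It follows that only countably many conformal tori can be minimally immersed in $\Sph^3$, that the immersed minimal tori of bounded area form a smoothly compact set, and that harmonic maps from a fixed torus to $\Sph^3$ do not bubble unless they are branched covers of great spheres.
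\end{abstract}

\section{Introduction}

In this paper we ask how a harmonic torus in $\Sph^3$ can move and how it can degenerate. Apart from the conformal maps into a great $2$-sphere, Hitchin~\cite{Hit} described every such map by a \emph{spectral triple}, made of a hyperelliptic curve and two differentials with integral periods, together with a line bundle. Varying the line bundle gives the isospectral deformations of the map. Our central result is that a minimal torus has no other deformations, and that the same is true of a harmonic map of positive spectral genus if the conformal type of its domain is held fixed (Theorem~\ref{thm:rigid}). We assume nothing about common zeroes of the differentials or singularities of the spectral curve. The following global statements result, for any constant $E_0$.
\begin{itemize}
\item The immersed minimal tori in $\Sph^3$ of area at most $E_0$ have finitely many conformal types and finitely many spectral triples (Theorem~\ref{thm:finite}).
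\item Up to reparametrisation they form a compact set in the $C^\infty$ topology. In particular their curvature is bounded in terms of $E_0$ alone (Theorem~\ref{thm:minimal}).
\item The harmonic maps from a fixed conformal torus to $\Sph^3$ of energy at most $E_0$, other than the conformal branched covers of great $2$-spheres, form a compact set in the $C^\infty$ topology (Theorem~\ref{thm:harmonic}).
\end{itemize}

Carberry and Ogilvie~\cite{CO18} used Whitham deformations to show that the space of spectral triples is a surface wherever certain conditions on common zeroes hold. On this surface the minimal tori are cut out by two equations, as are the maps with a given domain, so one expects isolated points. The infinitesimal theory does not decide the matter, since nothing forces these equations to be transverse. Spectral genus zero and one are described explicitly in~\cite{KSS,CO20}, and isoperiodic sets in arbitrary genus have recently been studied in~\cite{HOS}. Carberry~\cite{Car} constructed minimal tori of every spectral genus on a dense set of rectangular conformal types, and asked whether only countably many types occur, for rectangular tori and in general. Corollary~\ref{cor:countable} shows that this is so. In $\Sph^4$, by contrast, every compact Riemann surface occurs~\cite{Bry}. As for compactness, the theorem of Choi and Schoen~\cite{CS} requires embeddedness, so among tori in $\Sph^3$ it concerns only the Clifford torus~\cite{Bre}. For immersions and harmonic maps the general theory~\cite{SU,Par} gives convergence only up to bubbles.

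Our method is to replace transversality by functional transcendence. Given a nonconstant path of spectral triples, we take its Zariski closure $Z$ in a space of complex triples. The energy is an algebraic function and is constant on $Z$. On the other hand, the Ax--Schanuel theorem of Bakker and Tsimerman~\cite{BT}, which builds on~\cite{BCFN}, shows that $Z$ has a tangent direction for each element of its monodromy Lie algebra. We do not determine this algebra, but we show that it contains the inverse of the Kodaira--Spencer map of the path, which is an explicit B\'ezoutian. This produces a straight line in $Z$, and the line is incompatible with the reality of the triple. Ax--Schanuel theorems have been applied in a related spirit to Betti maps~\cite{ACZ} and to abelian differentials~\cite{BT}. The passage from discreteness to finiteness by o-minimality is familiar from Hodge theory~\cite{BKU}; here it requires a bound on the periods in terms of the energy.

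Section~\ref{sec:prelim} recalls the spectral data, and Section~\ref{sec:deform} derives the deformation equations in the form we need. Section~\ref{sec:bezout} inverts the Kodaira--Spencer map. Rigidity is proved in Section~\ref{sec:zariski} and finiteness in Section~\ref{sec:bounded}. Compactness and the other corollaries are in Section~\ref{sec:conseq}.

\section{Preliminaries}\label{sec:prelim}

Let $\T_\tau=\C/(\Z+\tau\Z)$, with coordinate $z=x+iy$, and put $T=\Im\tau>0$. We call $\tau$ \emph{reduced} if $|\tau|\ge1$ and $|\Re\tau|\le\frac12$. For $f:\T_\tau\to\Sph^3=\mathrm{SU}(2)$ write $\frac12f^{-1}df=\Phi\,dz-\Phi^*d\bar z$ and $D=d+\frac12f^{-1}df$. The energy is
\[
E=\tfrac12\int|df|^2=4\int\tr\Phi\Phi^*\,dx\,dy,
\]
and it equals the area when $f$ is conformal. The map is harmonic exactly when the connections
\[
D^\zeta=D+\zeta^{-1}\Phi\,dz-\zeta\,\Phi^*d\bar z,\qquad \zeta\in\C^\times,
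\]
are flat. We call a harmonic map \emph{degenerate} if it is constant or a conformal branched cover of a great $2$-sphere. By a \emph{minimal torus} we mean a conformal minimal immersion of some $\T_\tau$. It is never degenerate.

The following facts are due to Hitchin~\cite{Hit}; for polynomial Killing fields see also~\cite{PS,Bob,BFPP}. We have $D_{\bar z}\Phi=0$, and the constant $\det\Phi$ vanishes exactly when $f$ is conformal. The holonomy of $D^\zeta$ is trivial at $\zeta=\pm1$, and is trivial for all $\zeta$ if $f$ is degenerate. If $f$ is not degenerate, then the holonomy has distinct eigenvalues for generic $\zeta$, the field $\Phi$ is nowhere zero, and there is a nonzero trace-free polynomial
\[
\xi=\xi_0(z)+\xi_1(z)\zeta+\dots+\xi_d(z)\zeta^d,\qquad D^\zeta\xi=0.
\]

We take $d$ to be minimal. Then $\xi$ does not vanish for any $\zeta\in\C^\times$, and it is unique up to a constant. We have $\xi^2=P_f(\zeta)I$ for a polynomial $P_f$, and we scale $\xi$ so that $\zeta^{-d/2}\xi$ is Hermitian on the unit circle and $P_f(1)=1$. The lowest terms of $D^\zeta\xi=0$ are $[\Phi,\xi_0]=0$ and $D_{\bar z}\xi_0=0$, so
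\[
\xi_0=\lambda\Phi\quad\text{for a constant }\lambda\ne0 .
\]
The polynomial $P_f$ has a simple root at $0$ if $f$ is conformal, and no root there otherwise~\cite{Hit}.

Write $P_f=R^2P$, where $P$ has simple roots and $P(1)=1$. The \emph{spectral curve} is the smooth curve $\Sigma:\eta^2=P(\zeta)$, and its genus $g$ is the \emph{spectral genus}. Thus we always work with the normalisation of Hitchin's curve. If $P$ is constant we put $g=-1$. Let $\mu^1,\mu^2$ be the eigenvalues of the holonomy along $1,\tau$ on the eigenline where $\xi$ acts as $\eta_f=R\eta$, and put $\Theta^j=d\log\mu^j$. For $g\geq0$, Hitchin showed that these data form a spectral triple in the following sense. They are determined by $f$ up to a common sign of $\Theta^1,\Theta^2$.

\emph{A word on notation.} We write $\cP^n$ for the polynomials of degree at most $n$, regarded as sections of $\mathcal O(n)$, and $b(\infty)$ for the coefficient of $\zeta^n$ in $b\in\cP^n$. The real polynomials $\cP^n_\R$ are those with $b=\zeta^n\bar b$ on the unit circle. We write $\cS\subset\Sigma$ for the four points over $\zeta=\pm1$, and $\Res$ for the sum of the residues at the points over $\zeta=0$.

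\begin{defn}
A \emph{spectral triple} of genus $g\geq0$ is a triple $(P,b^1,b^2)\in\cP^{2g+2}_\R\times\cP^{g+3}_\R\times\cP^{g+3}_\R$ with the following properties.
\begin{enumerate}[label=(S.\arabic*)]
\item\label{S1} Curve: $P$ has simple roots in $\C\mathbb P^1$, none on the unit circle, and $P(1)=1$.
\item\label{S2} Poles: the differentials $\Theta^j=b^j\,d\zeta/(\zeta^2\eta)$ have double poles without residue over $0$ and $\infty$. The value $\tau$ of $\Theta^2/\Theta^1$ over $0$ has $\Im\tau>0$.
\item\label{S3} Periods: the integral of $\Theta^j$ along any path with endpoints in $\cS$, closed or not, lies in $2\pi i\Z$.
\end{enumerate}
The triple is \emph{conformal} if $P(0)=0$.
\end{defn}

Put $\Theta_0=\Theta^2-\bar\tau\Theta^1$ and $\Theta_\infty=\Theta^2-\tau\Theta^1$. These have poles only over $0$ and only over $\infty$ respectively. We write $p^j,p_0,p_\infty$ for local primitives of $\Theta^j,\Theta_0,\Theta_\infty$.

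For the triple of a map, differentiating an eigenvalue of the holonomy gives $\Theta^j$ as the integral of $\frac{d\zeta}{2\eta_f}\tr\xi(\zeta^{-2}\Phi\,dz+\Phi^*d\bar z)$ along the $j$th loop. Averaging over parallel loops, we find
\begin{equation}\label{eq:average}
\Theta_0=\frac{i\,d\zeta}{\zeta^2\eta_f}\int_{\T_\tau}\tr\xi\Phi\,dx\,dy,\qquad
\Theta_\infty=-\frac{i\,d\zeta}{\eta_f}\int_{\T_\tau}\tr\xi\Phi^*\,dx\,dy .
\end{equation}
Since $\tr\xi\xi_0=2P_f(0)+P_f'(0)\zeta+O(\zeta^2)$, the leading terms over $0$ are, whether or not $f$ is conformal,
\begin{equation}\label{eq:leading}
p_0\sim-\frac{2iT\eta_f}{\lambda\zeta},\qquad \Theta_\infty\sim-\frac{i\lambda E}{4\eta_f}\,d\zeta .
\end{equation}

The next lemma is a form of Hitchin's residue formula for the energy. Let $\Sigma_+$ be the part of $\Sigma$ over the closed unit disc.

\begin{lem}\label{lem:area}
For any spectral triple, the area of $\Sigma_+$ in the metric $|\Theta_\infty|^2$ is $-\pi\Res(p_0\Theta_\infty)$. For the triple of a harmonic map this equals $\pi TE$.
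\end{lem}

\begin{proof}
Integrate from a point of $\cS$ to define $p^j$. By~\ref{S3}, $u=\Re p^2-\tau\Re p^1$ is single valued. It vanishes on $\partial\Sigma_+$, because the $\Theta^j$ are imaginary there and each boundary component meets $\cS$. We have $2\,du=\Theta_\infty+\overline{\Theta_0}$, so $\Theta_\infty\wedge\overline{\Theta_\infty}=2\,d(u\overline{\Theta_\infty})$. Near a point over $0$, $2u=\overline{p_0}+O(1)$. Stokes' theorem now shows that the area is the conjugate of $-\pi\Res(p_0\Theta_\infty)$, and it is real. The second claim follows from~\eqref{eq:leading}.
\end{proof}

\section{Deformations of Spectral Triples}\label{sec:deform}

We shall treat conformal and nonconformal triples together, writing $\epsilon=0$ for the first case and $\epsilon=1$ for the second. Fix $g\geq0$ and $\epsilon$, and if $\epsilon=1$ also fix $\tau$.

\begin{defn}
Let $\cX$ be the smooth variety of complex triples $(P,b^1,b^2)$ with the following properties. The roots of $P$ are simple, $P(1)=1$ and $P(-1)\neq0$. Both $0$ and $\infty$ are roots of $P$ if $\epsilon=0$, and neither is if $\epsilon=1$. The $\Theta^j$ have double poles without residue over $0$ and $\infty$, where $\Theta^2/\Theta^1$ takes distinct values $\tau_0$ and $\tau_\infty$. If $\epsilon=1$ then $(\tau_0,\tau_\infty)=(\tau,\bar\tau)$.
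\end{defn}

On $\cX$ we put $\Theta_0=\Theta^2-\tau_\infty\Theta^1$ and $\Theta_\infty=\Theta^2-\tau_0\Theta^1$, and write
\[
\Theta_0=\frac{\beta_0\,d\zeta}{\zeta^{1+\epsilon}\eta},\qquad
\Theta_\infty=\frac{\beta_\infty\,d\zeta}{\zeta^{1-\epsilon}\eta},\qquad
A=\zeta^{\epsilon-1}P .
\]
Here $\beta_0,\beta_\infty\in\cP^{g+1}$, with $\beta_0(0)\neq0$ and $\beta_\infty(\infty)\ne0$. The polynomial $A\in\cP^{2g+2\epsilon}$ has all its roots in $\C^\times$. We shall need the following rational functions on $\cX$:
\begin{gather*}
W=\Res(p^1\Theta^2)=\frac{\Res(p_0\Theta_\infty)}{\tau_0-\tau_\infty},\qquad
\phi_\pm=\frac{\beta_\infty(\pm1)}{\beta_0(\pm1)},\qquad
m_\pm=\frac{P(\pm1)}{\beta_0(\pm1)\beta_\infty(\pm1)},\\
\gamma_0=\frac{\beta_0(0)^2}{A(0)},\qquad
\gamma_\infty=\frac{\beta_\infty(\infty)^2}{A(\infty)},\qquad
e_0=\frac{\beta_\infty(0)}{\beta_0(0)},\qquad
e_\infty=\frac{\beta_0(\infty)}{\beta_\infty(\infty)} .
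\end{gather*}

At a spectral triple, $\beta_\infty=\zeta^{g+1}\overline{\beta_0}$ and $P=\zeta^{g+1}|P|$ on the unit circle. So if $\beta_0$ and $\beta_\infty$ are coprime, then $|\phi_\pm|=1$ and $m_\pm>0$. At a spectral triple we also have
\begin{equation}\label{eq:bilinear}
e_0\gamma_0=e_\infty\gamma_\infty .
\end{equation}
Indeed, if $\epsilon=0$ then $e_0=e_\infty=0$. If $\epsilon=1$ then the two sides are complex conjugates, and $\Res(p_0\Theta_\infty)=-2e_0\gamma_0$ is real by Lemma~\ref{lem:area}.

A \emph{Whitham vector} is a tangent vector to $\cX$ along which all the integrals in~\ref{S3} are stationary. The tangent to any path of spectral triples in $\cX$ is one. The description that follows is standard~\cite{GS,CO18}.

Let a dot denote the derivative along a Whitham vector at fixed $\zeta$. Then $\dot\Theta^j=d\theta^j$ for a unique meromorphic function $\theta^j$ that is odd under the hyperelliptic involution. It vanishes on $\cS$. It has at most simple poles, lying over $0$, $\infty$ and the roots of $A$. At a root $\alpha$ of $A$, its polar part is that of $-\dot\alpha\,\Theta^j/d\zeta$. Put $\theta_0=\theta^2-\tau_\infty\theta^1$ and $\theta_\infty=\theta^2-\tau_0\theta^1$. When $\epsilon=1$ these are holomorphic over $\infty$ and $0$ respectively, since $\tau$ is fixed. Hence
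\[
\theta_0=\frac{(\zeta^2-1)c_0}{\zeta^{2\epsilon}\eta},\qquad
\theta_\infty=\frac{(\zeta^2-1)c_\infty}{\eta},\qquad c_0,c_\infty\in\cP^{g-1+2\epsilon},
\]
with $c_0(0)=0$ if $\epsilon=1$. At each root $\alpha$ of $A$,
\begin{equation}\label{eq:roots}
(\alpha^2-1)\big(c_0(\alpha),c_\infty(\alpha)\big)=-\dot\alpha\,\alpha^{\epsilon-1}\big(\beta_0(\alpha),\beta_\infty(\alpha)\big).
\end{equation}
So $A$ divides $c_0\beta_\infty-c_\infty\beta_0$. Comparing degrees, there is a constant $k$ such that
\begin{equation}\label{eq:k}
c_0\beta_\infty-c_\infty\beta_0=kA,\qquad
\theta_0\Theta_\infty-\theta_\infty\Theta_0=k\,(\zeta^2-1)\frac{d\zeta}{\zeta^2}.
\end{equation}

\begin{lem}\label{lem:whitham}
Every Whitham vector has $\dot W=0$. If one has $k\neq0$, then $g\geq1-\epsilon$ and $\beta_0,\beta_\infty$ are coprime. At a point where $\beta_0,\beta_\infty$ are coprime, the space of Whitham vectors has dimension at most one.
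\end{lem}

\begin{proof}
We have $\dot W=\Res(\theta^1\Theta^2-\theta^2\Theta^1)$. The differential here is a multiple of the one in~\eqref{eq:k}, which has no residue.

Suppose $k\ne0$. If $g=\epsilon=0$ then $c_0=c_\infty=0$, which is impossible. A common root of $\beta_0,\beta_\infty$ lies in $\C^\times$ and is a root of $A$ by~\eqref{eq:k}. By~\eqref{eq:roots} it is then a root of $c_0$ and $c_\infty$, so it is a double root of $A$. This too is impossible.

Finally, suppose that $\beta_0,\beta_\infty$ are coprime and $k=0$. Then $(c_0,c_\infty)$ is $(\beta_0,\beta_\infty)$ times an element of $\cP^{2\epsilon-2}$. This element is zero, by its degree if $\epsilon=0$ and because $c_0(0)=0$ if $\epsilon=1$. Thus $\dot\Theta^j=0$, and $\dot P=0$ by~\eqref{eq:roots}. So the linear function $k$ is injective on Whitham vectors.
\end{proof}

When there are common roots, a nonzero Whitham vector may have $k=0$. This cannot happen along a whole path.

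\begin{lem}\label{lem:kzero}
A real analytic path of spectral triples in $\cX$ along which $k\equiv0$ is constant.
\end{lem}

\begin{proof}
We have $\theta^j=u\,\Theta^j/d\zeta$ for $j=1,2$, where $u(\zeta,t)$ is rational in $\zeta$. It is holomorphic near $\zeta=0$ and vanishes there. The flow of $\partial_t-u\partial_\zeta$ gives germs of biholomorphisms $h_t:\Sigma(0)\to\Sigma(t)$, at a point over $0$, with $h_t^*\Theta^j(t)=\Theta^j(0)$.

The graph of $h_t$ lies in the algebraic curve in $\Sigma(0)\times\Sigma(t)$ on which the two nonconstant functions $\Theta^2/\Theta^1$ agree. On the normalisation of the component containing the graph, the two pullbacks of each $\Theta^j$ coincide. Compare their poles, recalling that $\Theta^2/\Theta^1$ lies in the upper half plane over $0$ and in the lower one over $\infty$. We see that the two pullbacks of $\zeta$ have the same divisor. Hence $h_t$ covers a dilation of the $\zeta$-plane, and $u=a(t)\zeta$.

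Now $\theta^1$ vanishes on $\cS$. If $a\neq0$ on an interval, then $\Theta^1(t)$ vanishes over $\zeta=1$ throughout that interval, and so $\Theta^1(0)$ has infinitely many zeroes. Therefore $a\equiv0$, and the functions $\Theta^j/d\zeta$ do not depend on $t$. They determine the triple.
\end{proof}

\begin{lem}\label{lem:rotation}
Along a Whitham vector, at a point where $\beta_0\beta_\infty$ does not vanish at $\pm1$,
\[
\frac{d}{dt}\log\frac{\phi_+}{\phi_-}=-2k(m_++m_-)+\frac{(1-\epsilon)k}{2}(\phi_+-\phi_-)\Big(\frac1{\gamma_\infty}-\frac1{\gamma_0\phi_+\phi_-}\Big).
\]
\end{lem}

\begin{proof}
Put $a_0=\dot\tau_0/(\tau_0-\tau_\infty)$ and $a_\infty=-\dot\tau_\infty/(\tau_0-\tau_\infty)$. Then
\[
\dot\Theta_\infty=d\theta_\infty-a_0(\Theta_0-\Theta_\infty),\qquad
\dot\Theta_0=d\theta_0+a_\infty(\Theta_0-\Theta_\infty).
\]
If $\epsilon=1$ then $a_0=a_\infty=0$. If $\epsilon=0$, then $\theta_\infty-a_0p_0$ is holomorphic over $0$ and $\theta_0-a_\infty p_\infty$ is holomorphic over $\infty$. At these points $p_0\Theta_0\sim-2\gamma_0\,d\zeta/\zeta^2$ and $p_\infty\Theta_\infty\sim2\gamma_\infty\,d\zeta$ respectively. The leading terms of~\eqref{eq:k} therefore give $a_0=-k/(2\gamma_0)$ and $a_\infty=k/(2\gamma_\infty)$.

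Next differentiate the second equation of~\eqref{eq:k} with respect to $\zeta$ at $\pm1$, where $\theta_0$ and $\theta_\infty$ vanish. This gives $d\theta_0/\Theta_0-d\theta_\infty/\Theta_\infty=\pm2km_\pm$ there. Since $\phi_\pm$ is the value of $\Theta_\infty/\Theta_0$ at $\pm1$,
\[
\dot\phi_\pm/\phi_\pm=\mp2km_\pm-a_0(\phi_\pm^{-1}-1)-a_\infty(1-\phi_\pm).
\]
Subtracting one of these equations from the other proves the lemma.
\end{proof}

\section{The B\'ezoutian}\label{sec:bezout}

Let $H=H^1(\Sigma,\C)$, and let $F^1\subset H$ consist of the holomorphic differentials $\psi\,d\zeta/\eta$ with $\psi\in\cP^{g-1}$. The intersection pairing identifies $H/F^1$ with the dual of $F^1$. Up to a universal constant, a differential of the second kind is paired with a holomorphic one by multiplying its primitive by the latter and summing the residues.

A tangent vector to $\cX$ has a Kodaira--Spencer map $\kappa:F^1\to H/F^1$, given by differentiating a holomorphic differential. The primitive of the derivative of $\psi\,d\zeta/\eta$ has polar part $-\dot\alpha\psi(\alpha)/\eta$ at a root $\alpha$ of $A$. So, up to a nonzero constant, $\kappa$ is the bilinear form
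\[
\kappa(\psi,\chi)=\sum_{A(\alpha)=0}\frac{\dot\alpha\,\psi(\alpha)\chi(\alpha)}{P'(\alpha)} .
\]

\textbf{Assumption:} In this section $g\geq1$, and $\kappa$ belongs to a Whitham vector with $k\neq0$, at a point where $\beta_0(\pm1)\neq0$ and $\phi_+\neq\phi_-$.

Define polynomials $N_\pm,M\in\cP^g$, and the B\'ezoutian $B$ of $N_+$ and $N_-$, by
\begin{gather*}
N_\pm=\frac{\beta_\infty-\phi_\pm\beta_0}{\zeta\mp1},\qquad
B(w,\zeta)=\frac{N_+(\zeta)N_-(w)-N_-(\zeta)N_+(w)}{\zeta-w},\\
M=\zeta B(0,\zeta)=N_-(0)N_+-N_+(0)N_- .
\end{gather*}
The polynomial $B$ is symmetric and lies in $\cP^{g-1}$ in each variable. We note that
\begin{equation}\label{eq:Nends}
N_\pm(0)=\mp\beta_0(0)(e_0-\phi_\pm),\qquad N_\pm(\infty)=\beta_\infty(\infty)(1-e_\infty\phi_\pm).
\end{equation}
The next lemma combines a residue formula of the kind used by Krichever~\cite{Kri} with the classical fact that the inverse of a Hankel matrix is a B\'ezoutian.

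\begin{lem}\label{lem:inverse}
For all $w\in\C$ and $\chi\in\cP^{g-1}$ we have $\kappa(B(w,\cdot),\chi)=k(\phi_--\phi_+)\chi(w)$. In particular $\kappa$ is invertible and $M\neq0$.
\end{lem}

\begin{proof}
Put $u_\pm=(\zeta\pm1)(c_\infty-\phi_\pm c_0)\in\cP^{g+2\epsilon}$. By~\eqref{eq:roots} and~\eqref{eq:k},
\[
u_\pm(\alpha)=-\dot\alpha\,\alpha^{\epsilon-1}N_\pm(\alpha),\qquad u_+N_--u_-N_+=k(\phi_--\phi_+)A .
\]
As $P'(\alpha)=\alpha^{1-\epsilon}A'(\alpha)$, for generic $w$ the number $\kappa(B(w,\cdot),\chi)$ is minus the sum of the residues of
\[
\frac{\big(u_+(\zeta)N_-(w)-u_-(\zeta)N_+(w)\big)\chi(\zeta)}{(\zeta-w)A(\zeta)}\,d\zeta
\]
at the roots of $A$. This differential is regular at $\infty$. Its only other pole is at $w$, with residue $k(\phi_--\phi_+)\chi(w)$.
\end{proof}

Thus $\kappa^{-1}$ takes a cohomology class to a holomorphic differential. The object of interest is the line in $\cX$ on which $P$ is fixed and
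\begin{equation}\label{eq:line}
\Theta^j(s)=\Theta^j+s\,\kappa^{-1}[\Theta^j],\qquad s\in\C .
\end{equation}

\begin{lem}\label{lem:line}
If $W$ is constant on the line~\eqref{eq:line}, then
\begin{equation}\label{eq:star}
(e_0-\phi_+)(1-e_\infty\phi_-)+(e_0-\phi_-)(1-e_\infty\phi_+)=0 .
\end{equation}
In this case, after rescaling $s$, the line is
\begin{equation}\label{eq:line2}
\beta_{0,s}=\beta_0+s\,\zeta^{\epsilon}M,\qquad \beta_{\infty,s}=\beta_\infty+s\,r\,\zeta^{1-\epsilon}M,
\end{equation}
where $r\neq0$ satisfies, for both choices of sign,
\begin{equation}\label{eq:r}
\pm r\,\gamma_0(e_0-\phi_\pm)=\gamma_\infty(1-e_\infty\phi_\pm).
\end{equation}
The functions $\gamma_0,\gamma_\infty,e_0,e_\infty$ are constant on the line.
\end{lem}

\begin{proof}
Put $n_0=\beta_0(0)/A(0)$ and $n_\infty=\beta_\infty(\infty)/A(\infty)$. We have
\[
\Res\frac{p_0\chi\,d\zeta}{\eta}=-2(2-\epsilon)\,n_0\,\chi(0),
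\]
and the residues of $p_\infty\chi\,d\zeta/\eta$ over $\infty$ sum to $-2(2-\epsilon)\,n_\infty\,\chi(\infty)$. By Lemma~\ref{lem:inverse}, up to one common nonzero factor,
\[
\kappa^{-1}[\Theta_0]=n_0B(0,\zeta)\frac{d\zeta}\eta,\qquad
\kappa^{-1}[\Theta_\infty]=n_\infty B(\infty,\zeta)\frac{d\zeta}\eta .
\]
The derivative of $\Res(p_0\Theta_\infty)$ along the line is $\Res(p_0\,\kappa^{-1}[\Theta_\infty])$, and $\tau_0,\tau_\infty$ do not change. So the derivative of $W$ is a nonzero multiple of
\[
B(\infty,0)=M(\infty)=N_-(0)N_+(\infty)-N_+(0)N_-(\infty).
\]
By~\eqref{eq:Nends}, this vanishes exactly when~\eqref{eq:star} holds.

Suppose that it does. Since $\phi_+\ne\phi_-$, neither $(N_+(0),N_-(0))$ nor $(N_+(\infty),N_-(\infty))$ is zero. Hence $N_\pm(\infty)=\nu N_\pm(0)$ for some $\nu\neq0$, and
\[
B(\infty,\cdot)=N_+(\infty)N_--N_-(\infty)N_+=-\nu M .
\]
This gives~\eqref{eq:line2} with $r=-\nu n_\infty/n_0$, and~\eqref{eq:r} follows from~\eqref{eq:Nends}. The last claim holds because $M(0)=M(\infty)=0$.
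\end{proof}

\section{The Zariski Closure of a Deformation}\label{sec:zariski}

The groups $V=H^1(\Sigma,\cS)$ form an admissible graded-polarisable variation of integral mixed Hodge structure over $\cX$, with Gauss--Manin connection $\nabla$. Its weight one quotient is $H$. The space $F^1V$ consists of the holomorphic differentials and maps isomorphically to $F^1\subset H$. The classes of $\Theta^1,\Theta^2$ form an algebraic section $v$ of $V\oplus V$, and the Whitham vectors are the solutions $X$ of $\nabla_Xv=0$.

Let $Z^\circ\subset\cX$ be a smooth irreducible locally closed subvariety, with base point $q_0$. Let $G\subset\mathrm{GL}(V_{q_0})$ be the Zariski closure of its monodromy group. The Lie algebra of $G$ extends to a flat subbundle $\mathfrak g\subset\End V$, with image $\mathfrak h\subset\End H$. These bundles do not change when $Z^\circ$ is replaced by a dense Zariski open subset. We use two known results.

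\begin{enumerate}[label=(F.\arabic*)]
\item\label{F1} Ax--Schanuel~\cite[Theorem 1.3 and Section 2]{BT}. Let $\mathcal L$ be the analytic manifold of pairs $(q,h)$, where $q\in Z^\circ$ and $h:V_q\to V_{q_0}$ is parallel transport along a path in $Z^\circ$. Its Zariski closure $\Omega$ is a $G$-torsor over $Z^\circ$. Let $Y\subset\Omega$ be an irreducible algebraic subvariety and $U$ an irreducible component of $Y\cap\mathcal L$. If the projection of $U$ is Zariski dense in $Z^\circ$, then $\dim Y-\dim U\geq\dim G$.
\item\label{F2} Monodromy~\cite{And}. Each $\mathfrak g_q$ is a mixed Hodge substructure of $\End V_q$, and each $\mathfrak h_q$ is a Hodge substructure of $\End H_q$. The Kodaira--Spencer map of any vector tangent to $Z^\circ$ at $q$ lies in $\mathfrak h_q^{-1,1}$.
\end{enumerate}
The last assertion is a consequence of the theorem of the fixed part: the Kodaira--Spencer map annihilates every tensor fixed by the connected monodromy group of $H$, and that group is semisimple.

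\textbf{Assumption:} Until the end of this section, $t\mapsto q(t)$ is a nonconstant real analytic path of spectral triples in $\cX$, and $g\geq1$ if $\epsilon=1$. We shall reach a contradiction.

Let $Z$ be the Zariski closure of the path in $\cX$. It is irreducible, and a proper closed subvariety of $Z$ contains $q(t)$ only for a discrete set of $t$. We say that a statement holds for \emph{general} $t$ if it holds outside a discrete set.

By Lemma~\ref{lem:kzero}, $k\neq0$ for general $t$. By Lemma~\ref{lem:whitham}, it follows that $g\geq1$, that $\beta_0,\beta_\infty$ are coprime for general $t$, and that $W$ is constant on $Z$. Since $m_\pm>0$, Lemma~\ref{lem:rotation} shows that for general $t$
\begin{equation}\label{eq:general}
\phi_+\neq\phi_-,\qquad\text{and}\qquad \phi_+\neq-\phi_-\ \text{ if }\epsilon=1 .
\end{equation}
So Section~\ref{sec:bezout} applies to the tangent vector of the path for general $t$.

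\begin{lem}\label{lem:tangent}
There is a smooth dense Zariski open subset $Z^\circ\subset Z$ such that
\[
T_qZ=\{X\in T_q\cX:\nabla_Xv\in\mathfrak g_q\,v(q)\}\qquad\text{for all }q\in Z^\circ .
\]
\end{lem}

\begin{proof}
Start with a smooth dense open $Z^\circ$ on which $\beta_0,\beta_\infty$ are coprime, and take $q_0\in Z^\circ$ on the path. Near $q_0$ the path extends to a complex analytic curve $\Gamma\subset Z^\circ$ along which $v$ is flat. Consider the algebraic set
\[
Y'=\{(q,h)\in\Omega: h\,v(q)=v(q_0)\}.
\]
Its nonempty fibres over $Z^\circ$ are cosets of the stabiliser $G_v$ of $v(q_0)$. It contains the lift of $\Gamma$ to $\mathcal L$. Let $Y$ be a component of $Y'$, and $U$ a component of $Y\cap\mathcal L$, each containing this lift. The section $v$ is flat along the projection of $U$, so $\dim U=1$ by Lemma~\ref{lem:whitham}. By~\ref{F1},
\[
\dim Z+\dim G_v\geq\dim Y\geq1+\dim G .
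\]

The image of $Y'$ is constructible and Zariski dense, so we may shrink $Z^\circ$ to lie inside it. In a local flat trivialisation, $v$ then takes its values in a single $G$-orbit. Hence $T_qZ$ is contained in the space on the right of the stated equation. By Lemma~\ref{lem:whitham}, that space has dimension at most $1+\dim G-\dim G_v$, which is at most $\dim Z$.
\end{proof}

\begin{lem}\label{lem:inZ}
For general $t$, the line~\eqref{eq:line} through $q(t)$ is contained in $Z$.
\end{lem}

\begin{proof}
Shrink $Z^\circ$ so that the map $(P,b^1,b^2)\mapsto P$ has constant rank on it, and let $q=q(t)\in Z^\circ$. By~\ref{F2}, $\kappa:H^{1,0}\to H^{0,1}$ lies in $\mathfrak h_q^{-1,1}$, so its conjugate $\bar\kappa$ lies in $\mathfrak h_q^{1,-1}$. For $u,u'\in\mathfrak h_q^{1,-1}$ we have
\[
[u,[u',\kappa]]=-u\kappa u'-u'\kappa u .
\]
By induction, $(\bar\kappa\kappa)^n\bar\kappa\in\mathfrak h_q^{1,-1}$ for all $n\geq0$. The endomorphism $\bar\kappa\kappa$ of $H^{1,0}$ is invertible, so its inverse is a polynomial in it. Hence
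\[
\kappa^{-1}=(\bar\kappa\kappa)^{-1}\bar\kappa\in\mathfrak h_q^{1,-1}.
\]
Morphisms of mixed Hodge structure are strict, so $\kappa^{-1}$ lifts to some $u\in F^1\mathfrak g_q$. This $u$ maps $V_q$ into $F^1V_q$ and annihilates $F^1V_q$.

Now consider the triples with the same $P$ as $q$. Over them $V$ is constant. They carry the vector field $X$ that adds the holomorphic differential $u[\Theta^j]=\kappa^{-1}[\Theta^j]$ to $\Theta^j$, and this field satisfies $\nabla_Xv=uv$. Near $q$, those of these triples that lie in $Z^\circ$ form a submanifold on which $\mathfrak g$ is constant. By Lemma~\ref{lem:tangent}, $X$ is tangent to this submanifold. Since $u$ annihilates $F^1V_q$, the integral curve of $X$ through $q$ is the line~\eqref{eq:line}. So an open piece of the line lies in $Z$, and therefore all of it does.
\end{proof}

\begin{thm}\label{thm:rigid}
A real analytic path of spectral triples of genus $g$ is constant in each of the following cases:
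\begin{enumerate}[label=(\alph*)]
\item the triples are conformal;
\item the triples are nonconformal, they all have the same $\tau$, and $g\geq1$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose not, so that the preceding discussion applies. Since $W$ is constant on $Z$, Lemmata~\ref{lem:inZ} and~\ref{lem:line} show that~\eqref{eq:star} holds for general $t$. It therefore holds on $Z$, wherever its terms are defined.

If $\epsilon=0$, then~\eqref{eq:star} says that $\phi_-=-\phi_+$. Lemma~\ref{lem:rotation} then gives a second identity along the path, and hence on $Z$:
\begin{equation}\label{eq:starstar}
2(m_++m_-)=\frac{\phi_+}{\gamma_\infty}+\frac1{\gamma_0\phi_+}.
\end{equation}

The coefficients of $M$ are rational functions on $Z$, regular where $\beta_0(\pm1)\neq0$. Fix a general $t$, at which in particular the orders of vanishing of $M$ at $1$ and at $-1$ take their least values on $Z$. We examine the line~\eqref{eq:line2} through $q(t)$. A subscript $s$ denotes the value of a quantity on the line, and no subscript its value at $q(t)$. With $M_\pm=(\pm1)^\epsilon M(\pm1)$ we have
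\begin{equation}\label{eq:phis}
\phi_{\pm,s}=\frac{\beta_\infty(\pm1)\pm rsM_\pm}{\beta_0(\pm1)+sM_\pm}.
\end{equation}
If $\phi_{\pm,s}$ is independent of $s$, for one choice of the sign, then for that sign
\begin{equation}\label{eq:Ns}
N_{\pm,s}=N_\pm+sM\,\frac{r\zeta^{1-\epsilon}-\phi_\pm\zeta^\epsilon}{\zeta\mp1},\qquad N_{\pm,s}(0)=N_\pm(0).
\end{equation}
The fraction here has a pole at $\pm1$ unless $\phi_\pm=\pm r$.

\emph{Case 1: $e_0e_\infty\neq1$.} The M\"obius transformation
\[
\iota(w)=\frac{\gamma_\infty(1-e_\infty w)}{\gamma_0(e_0-w)}
\]
is the same at all points of the line, and it is an involution by~\eqref{eq:bilinear}. Equation~\eqref{eq:r} says that $\iota(\phi_\pm)=\pm r$. In particular $\phi_\pm\neq e_0$, so $N_\pm(0)\neq0$. Equation~\eqref{eq:star} on the line says that
\[
\iota(\phi_{+,s})=-\iota(\phi_{-,s}).
\]
So the functions $\phi_{\pm,s}$ are either both constant or both nonconstant.

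Suppose they are constant. By~\eqref{eq:Ns},
\[
M_s=M\Big(1+sN_-(0)\frac{r\zeta^{1-\epsilon}-\phi_+\zeta^\epsilon}{\zeta-1}-sN_+(0)\frac{r\zeta^{1-\epsilon}-\phi_-\zeta^\epsilon}{\zeta+1}\Big).
\]
By the choice of $t$, the order of $M_s$ at $\pm1$ is at least that of $M$. So the bracket has no poles, and $\phi_\pm=\pm r$.

Suppose they are nonconstant. Then $M_\pm\neq0$, so as $s\to\infty$ we have $\phi_{\pm,s}\to\pm r$ and $m_{\pm,s}\to0$. In the limit $\iota(r)=-\iota(-r)$. As $\iota(\pm r)=\phi_\pm$, this says that $\phi_+=-\phi_-$.

Under either alternative $\phi_+=-\phi_-$, which contradicts~\eqref{eq:general} if $\epsilon=1$. If $\epsilon=0$, then $\iota(w)=-\gamma_\infty/(\gamma_0w)$, and~\eqref{eq:starstar} on the line reads
\[
2\gamma_\infty(m_{+,s}+m_{-,s})=\phi_{+,s}-\iota(\phi_{+,s}).
\]
At $s=0$ we have $m_\pm>0$, so $\phi_+\neq r$. This excludes the first alternative. Under the second, letting $s\to\infty$ gives $r=\iota(r)=\phi_+$, again a contradiction.

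\emph{Case 2: $e_0e_\infty=1$.} Here $\epsilon=1$, and~\eqref{eq:star} becomes $(e_0-\phi_+)(e_0-\phi_-)=0$. Exactly one factor vanishes at $q(t)$. Say $\phi_+=e_0$; the other possibility is treated in the same way with the signs exchanged. Then~\eqref{eq:r} with the lower sign and~\eqref{eq:bilinear} give $r=-e_0$, so $r\neq\phi_+$.

For small $s$ we have $\phi_{-,s}\neq e_0$, and so $\phi_{+,s}=e_0$. Hence $N_{+,s}(0)=0$, and $M_s$ is a nonzero multiple of $N_{+,s}$. By~\eqref{eq:Ns}, for small $s\neq0$ the order of $M_s$ at $1$ is less than that of $M$. This contradicts the choice of $t$.
\end{proof}

\section{Tori of Bounded Energy}\label{sec:bounded}

To pass from rigidity to finiteness, we must bound the genus and the periods.

\textbf{Assumption:} We fix $E_0$, and let $\mathcal F$ be one of two families of maps with $E\le E_0$. In case (a), $\mathcal F$ consists of the minimal tori, with arbitrary reduced $\tau$. In case (b), it consists of the nonconformal harmonic maps from $\T_\tau$, for one fixed reduced $\tau$. The letter $C$ denotes constants that depend only on $\mathcal F$.

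\begin{lem}\label{lem:genus}
The spectral genus is bounded on $\mathcal F$.
\end{lem}

\begin{proof}
In case (a) this is a theorem of Ferus, Leschke, Pedit and Pinkall~\cite[Section 6]{FLPP}, who bound the area of a minimal torus from below by a quadratic function of its spectral genus. In case (b) we follow their idea of counting solutions of a Dirac equation, but make the count by Rozenblum's covering method~\cite{Roz}.

At each of the $2g+2$ roots $\alpha$ of $P$, the endomorphism $\xi(\alpha)$ is nonzero, nilpotent and parallel. The holonomy commutes with it, so has a repeated eigenvalue, which is $\pm1$. Hence there is a nonzero $D^\alpha$-parallel section $\psi_\alpha$ on the fourfold cover $\C/(2\Z+2\tau\Z)$. The pair $\Psi=(\Psi_1,\Psi_2)=(\psi_\alpha,\alpha\psi_\alpha)$ solves the system
\[
D_{\bar z}\Psi_1=\Phi^*\Psi_2,\qquad D_z\Psi_2=-\Phi\Psi_1,
\]
which does not involve $\alpha$. These solutions are linearly independent. Indeed $\Phi^*$ is invertible, so $\sum a_\alpha\psi_\alpha=0$ implies $\sum a_\alpha\alpha^n\psi_\alpha=0$ for all $n\geq0$.

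Let $\delta>0$. About each point take the largest disc, of radius at most $\frac12$, on which $\int|df|^2\le\delta$. By Besicovitch's theorem, some $n\le C(1+\delta^{-1})$ of these discs $B_i$ cover the torus, with overlap bounded by an absolute constant. Let $\Psi$ be a solution with mean zero on each $B_i$. The Calder\'on--Zygmund, H\"older and Sobolev--Poincar\'e inequalities give
\[
\|d\Psi\|_{L^{4/3}}^{4/3}\le C\int\big(|df||\Psi|\big)^{4/3}
\le C\sum_i\|df\|_{L^2(B_i)}^{4/3}\|\Psi\|_{L^4(B_i)}^{4/3}
\le C\delta^{2/3}\|d\Psi\|_{L^{4/3}}^{4/3}.
\]
For a small fixed $\delta$ this forces $\Psi=0$. Therefore $2g+2\le4n$.
\end{proof}

\begin{lem}\label{lem:length}
The length of $\partial\Sigma_+$ in the metric $|\Theta_\infty|^2$ is bounded on $\mathcal F$.
\end{lem}

\begin{proof}
On the unit circle $\xi/\eta_f$ is Hermitian with eigenvalues $\pm1$. By~\eqref{eq:average} it is enough to bound $\int|df|\,dx\,dy$. In case (b) the Cauchy--Schwarz inequality does this.

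In case (a) the number $T$ is not bounded a priori, and we use the standard neck estimate~\cite{Par}. Put $e(y)=\int_0^1|f_x|^2dx$. By conformality, $\int_0^Te\,dy=E$ and $\int|df|\le\sqrt2\int_0^T\sqrt e\,dy$. By the small energy estimate of~\cite{SU}, there is a nonempty union $J\subset\R/T\Z$ of boundedly many intervals, each of bounded length, such that $|df|\le1$ wherever $y\notin J$. The integral of $\sqrt e$ over $J$ is bounded by Cauchy--Schwarz.

On a complementary interval $(a,b)$, the equation $\Delta f=-|df|^2f$ and Wirtinger's inequality give
\[
\tfrac12e''=\int_0^1\big(|df_x|^2-|df|^2|f_x|^2\big)dx\geq(4\pi^2-1)e .
\]
As $e\le1$ there, the maximum principle yields $e(y)\le\exp(a-y)+\exp(y-b)$. So $\int_a^b\sqrt e\,dy\le4$.
\end{proof}

\begin{lem}\label{lem:periods}
Let $f\in\mathcal F$ have $g\geq0$. Let $\gamma$ be a lift to $\Sigma$ of a straight segment in the closed unit disc that avoids the branch points. Then
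\[
\Big|\Re\int_\gamma\Theta_\infty\Big|\le CT,\qquad \Big|\Im\int_\gamma\Theta_\infty\Big|\le C .
\]
\end{lem}

\begin{proof}
Write $\Theta_\infty=h\,d\zeta$. Then $h$ is a constant times $\prod(\zeta-a_i)^{n_i}$, where the $a_i\in\C$ are distinct, $n_i\in\frac12\Z\setminus\{0\}$, and $\sum|n_i|\le C$ by Lemma~\ref{lem:genus}. Put
\[
\delta(\zeta)=\min\big(1,\min_i|\zeta-a_i|\big),\qquad \ell=\delta\,|h| .
\]
For $|\zeta|\le1$, let $B_\zeta$ be the intersection of the unit disc with the disc of radius $\delta(\zeta)/2$ about $\zeta$. On $B_\zeta$ the function $|h|$ varies by a bounded factor. So, in the metric $|\Theta_\infty|^2$, a lift of $B_\zeta$ has area at least $\ell(\zeta)^2/C$ and diameter at most $C\ell(\zeta)$.

We first show that $\ell\le C$ on the closed unit disc. The periods of $\Theta_\infty$ lie in $2\pi i(\Z+\tau\Z)$, so $u=\Re\int\Theta_\infty$ is a well-defined map $\Sigma_+\to\R/2\pi T\Z$. The length of a regular level set of $u$ is the integral over it of the closed form $\Im\Theta_\infty$. By Stokes' theorem and Lemma~\ref{lem:length}, any two of these lengths differ by at most $C$. By the coarea formula and Lemma~\ref{lem:area}, their average is $E/2$. So they are all at most $C$, and the preimage under $u$ of an arc of length $l$ has area at most $Cl$. Applied to a lift of $B_\zeta$, this gives $\ell^2\le C\ell$, as required.

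Now cut the segment into boundedly many pieces, on each of which the same point $a\in\{a_i\}$ is nearest. Fix a piece. Put $r=|\zeta-a|$, and let $r_0$ be the distance from $a$ to the line containing the segment. Let $L$ be a large constant. Remove from the piece the points at which
\[
r\le2r_0,\qquad\text{or}\qquad r\geq1/L,\qquad\text{or}\qquad L^{-1}\le r/|a-a_i|\le L\ \text{ for some }a_i\ne a .
\]
The integral of $|d\zeta|/\delta$ over the removed points is bounded. Since $\ell\le C$, they contribute a bounded amount to $\int_\gamma|\Theta_\infty|$.

What remains is a bounded number of segments. On each, $r$ runs monotonically through an interval $(r_1,r_2)$, we have $\delta=r$ and $|d\zeta|\le2|dr|$, and on the whole annulus $r_1<r<r_2$
\[
h=c\,(\zeta-a)^n\Big(1+L^{-1}O\Big(\frac{r_1}r+\frac r{r_2}\Big)\Big),\qquad c\ne0,\quad n\in\tfrac12\Z .
\]
If $n\neq-1$, then $\int|h||d\zeta|\le C\sup r|h|\le C$ on this segment.

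If $n=-1$, then $h$ is single valued on the annulus. Integrating around the circle $r=\sqrt{r_1r_2}$ shows that the expansion remains valid when $c$ is replaced by $\frac1{2\pi i}\oint h\,d\zeta$. So we may assume that $c$ is a nonzero element of $\Z+\tau\Z$. Then $|c|\geq1$ because $\tau$ is reduced, and $|c|\le C$ because $\ell\le C$. This segment contributes
\[
\pm c\log(r_2/r_1)+O(1)
\]
to the integral. The sets $B_\zeta$ at its points with $r=4^{-j}r_2$, $j\geq1$, are disjoint, and each has area at least $1/C$. So $\log(r_2/r_1)\le CT$ by Lemma~\ref{lem:area}. If $c\in\Z$, the main term is therefore real and at most $CT$ in size. If $c\notin\Z$, then $T\le|c|\le C$ and the main term is bounded.
\end{proof}

\begin{thm}\label{thm:finite}
Let $E_0>0$.
\begin{enumerate}[label=(\alph*)]
\item The minimal tori in $\Sph^3$ of area at most $E_0$, taken with reduced $\tau$, have finitely many spectral triples. In particular they have finitely many conformal types.
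\item For each $\tau$, the harmonic maps $\T_\tau\to\Sph^3$ of energy at most $E_0$ and positive spectral genus have finitely many spectral triples.
\end{enumerate}
\end{thm}

\begin{proof}
In (b) we may take $\tau$ to be reduced, and the conformal maps are covered by (a). So we work with $\mathcal F$. By Lemma~\ref{lem:genus} we may fix $g$, with $g\geq1$ in case (b).

Call a path in $\Sigma$ \emph{short} if it lifts a polygonal path with at most five edges that lies in the closed unit disc, has its endpoints in $\{\pm1\}$, and avoids $0$ and the roots of $P$. If the integrals of $\Theta^1,\Theta^2$ along a short path are $2\pi in_1,2\pi in_2$, then that of $\Theta_\infty$ is
\[
2\pi Tn_1+2\pi i(n_2-n_1\Re\tau).
\]
By Lemma~\ref{lem:periods}, $|n_1|,|n_2|\le C_0$ for a constant $C_0$ depending only on $\mathcal F$.

Let $\mathcal D$ be the set of real triples in $\cX$ that satisfy~\ref{S1} and~\ref{S2}, and for which the integrals of $\Theta^1,\Theta^2$ along every short path lie in the finite set $\{2\pi in:n\in\Z,\ |n|\le C_0\}$. It contains all the triples in question. The projections of the short paths generate the fundamental groupoid of the punctured disc based at $\pm1$. By reality, the integral along the reflection of a path in the unit circle is minus the conjugate of the integral along the path. Hence every element of $\mathcal D$ satisfies~\ref{S3} and is a spectral triple.

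The integral along a short path is the integral of a function that is semialgebraic in the path variable, the triple and the vertices. Such integrals are definable, as functions of the parameters, in the structure $\R_{\mathrm{an},\exp}$~\cite{CLR,CM}. So $\mathcal D$ is definable in this structure, which is o-minimal and has analytic cell decomposition~\cite{DM}. If $\mathcal D$ were infinite, it would therefore contain a nonconstant real analytic path. This contradicts Theorem~\ref{thm:rigid}.
\end{proof}

\section{Consequences}\label{sec:conseq}

We now return from triples to maps. Let $\Delta_j(\zeta)=\mu^j+1/\mu^j$ be the traces of the holonomy. They depend continuously on $f$ and $\tau$. The triple determines them, because $\mu^j=1$ on $\cS$. Conversely, together with $\tau$ they determine the triple up to sign.

\begin{cor}\label{cor:countable}
Only countably many conformal tori admit a conformal minimal immersion in $\Sph^3$. In a continuous one-parameter family of minimal tori, the conformal type and the spectral triple are constant. The spectral triple is also constant in such a family of harmonic maps of positive spectral genus from a fixed torus.
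\end{cor}

\begin{proof}
By Theorem~\ref{thm:finite}, in each case $(\tau,\Delta_1,\Delta_2)$ takes only countably many values.
\end{proof}

For compactness we must take account of the singularities of Hitchin's curve, which are recorded by $P_f$. The holonomy commutes with $\xi$, which does not vanish on $\C^\times$. So it has the form $\frac12\Delta_jI+h_j\xi$ with $h_j$ holomorphic on $\C^\times$, and
\begin{equation}\label{eq:divides}
\Delta_j^2-4=4h_j^2P_f,\qquad j=1,2 .
\end{equation}

\begin{lem}\label{lem:fibre}
A sequence of harmonic maps $\T_\tau\to\Sph^3$ with the same spectral triple has a subsequence that converges smoothly to a nondegenerate harmonic map.
\end{lem}

\begin{proof}
At a common zero of $\Delta_1^2-4$ and $\Delta_2^2-4$ we have $\Re p^1=\Re p^2=0$. But $|\Re p^2-\tau\Re p^1|\to\infty$ as $\zeta\to0$ or $\infty$, so there are finitely many such zeroes. By~\eqref{eq:divides}, there are finitely many possibilities for $P_f$. For each of them,~\eqref{eq:leading} determines $|\lambda|$.

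On the unit circle $\tr\xi\xi^*=2|P_f|$, and $\lambda\Phi=\xi_0$ is the mean of $\xi$ over this circle. So $|df|$ is uniformly bounded along the sequence. Elliptic regularity for $\Delta f=-|df|^2f$ bounds all higher derivatives, so a subsequence converges smoothly. The limit has the same nonconstant traces $\Delta_j$, and is therefore not degenerate.
\end{proof}

\begin{thm}\label{thm:minimal}
Every sequence of minimal immersions of a torus in $\Sph^3$ with bounded area has a subsequence that, after reparametrisation, converges smoothly to a minimal immersion. In particular, the second fundamental form of an immersed minimal torus in $\Sph^3$ is bounded in terms of its area.
\end{thm}

\begin{proof}
Parametrise conformally, with reduced $\tau$. By Theorem~\ref{thm:finite}, we may assume that $\tau$ and the triple are constant along the sequence. The limit given by Lemma~\ref{lem:fibre} is conformal and nondegenerate, so its $\Phi$ is nowhere zero and it is an immersion.
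\end{proof}

\begin{thm}\label{thm:harmonic}
For each $\tau$ and $E_0$, the harmonic maps $\T_\tau\to\Sph^3$ of energy at most $E_0$ that are not conformal branched covers of great $2$-spheres form a compact set in the $C^\infty$ topology. In particular, so do the harmonic maps $\T_\tau\to\Sph^2$ of degree zero and energy at most $E_0$.
\end{thm}

\begin{proof}
Theorem~\ref{thm:finite} and Lemma~\ref{lem:fibre} deal with the minimal tori and with the maps of positive spectral genus. There remain the constant maps and the nonconformal maps with $g\le0$. We claim that these have constant $|df|$.

If $g=0$, then $\log\mu^j=\eta(a_j-\bar a_j\zeta)/\zeta$ modulo $\pi i\Z$, with $a_2=\tau a_1\ne0$. For $|\zeta|\neq1$, the two numbers $a_j-\bar a_j\zeta$ are linearly independent over $\R$. So off the unit circle, the common zeroes of the functions $\Delta_j^2-4$ are the roots of $P$, and they are simple. If $g=-1$, then $\log|\mu^j|=\Re\big(a_j(\zeta^{-1}-\bar\zeta)\big)$, and there are no common zeroes off the unit circle.

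Since $P_f$ has no roots on the unit circle,~\eqref{eq:divides} gives $P_f=P$ in both cases, so $d\le1$. Then $|\lambda|^2\tr\Phi\Phi^*=\tr\xi_0\xi_0^*$ is equal to $2$ if $d=0$, and to the coefficient of $\zeta$ in $P$ if $d=1$. This proves the claim.

For these maps the energy bounds $|df|$, so a subsequence converges smoothly. The limit also has constant $|df|$. It is not a branched cover of a sphere, since such a cover by a torus has branch points. The last assertion follows because a nonconstant conformal map to $\Sph^2$ has nonzero degree.
\end{proof}

Both exceptions in these results are necessary. Branched covers of a fixed degree can bubble. In spectral genus zero, the maps
\[
f_a(x+iy)=(e^{2\pi ix}\cos a,\ e^{2\pi iy}\sin a),\qquad 0<a<\pi/4,
\]
from the square torus to $\Sph^3\subset\C^2$ are harmonic with energy $2\pi^2$. Their Hopf differentials vary with $a$, and so therefore do their spectral triples.

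We close with two limitations. The use of o-minimality gives no explicit bound for the number of spectral triples or for the curvature. Also, the argument does not cover tori of nonzero constant mean curvature in $\Sph^3$. For these the analogue of the differential in~\eqref{eq:k} has a residue, so $W$ need not be constant on the Zariski closure of a deformation.

\end{document}
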